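\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Bilinear Hilbert transforms with variable coefficients]{On the boundedness of bilinear Hilbert transforms with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bilinear Hilbert transform remains bounded when the translations $x\pm t$ are replaced by real-analytic functions $\gamma_1(x,t)$ and $\gamma_2(x,t)$ in general position. The $L^p\times L^q\to L^r$ bound holds for $2<p,q<\infty$ and $1<r<2$. If the curvature of the underlying web is of finite type, it holds for all $1<p,q,r<\infty$ and smoothness suffices. Smoothness alone does not. It follows that the bilinear Hilbert transform along $(t,P(t))$ is bounded for every real polynomial $P$, including the resonant case in which $P$ has both a linear and a quadratic term.
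\end{abstract}

\maketitle

\section{Introduction}

This paper concerns \emph{bilinear Hilbert transforms with variable coefficients}, by which we mean the operators
\[
T(f,g)(x)=\pv\int f(\gamma_1(x,t))\,g(\gamma_2(x,t))\,\chi(x,t)\,\frac{\dd t}{t},
\]
where $\chi\in\mathcal C_c^\infty(\R^2)$ and $\gamma_1,\gamma_2$ are smooth and real-valued near $\supp\chi$. These are bilinear Fourier integral operators with singular amplitudes. For instance, if $\gamma_j(x,t)=\varphi_j(x)+a_j(x)t$, then the phase is $\varphi_1(x)\xi+\varphi_2(x)\eta$ and the amplitude is a smoothed multiple of $\operatorname{sgn}(a_1(x)\xi+a_2(x)\eta)$.

The theory of bilinear Fourier integral operators, developed in \cite{GP,RRS,RRS2,KMT}, deals with amplitudes in the classes $S^m_{1,0}(n,2)$, defined by
\[
|\partial_x^\gamma\partial_{\xi,\eta}^\alpha\sigma(x,\xi,\eta)|\leq C_{\alpha,\gamma}(1+|\xi|+|\eta|)^{m-|\alpha|}.
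\]
In particular S.~Rodr\'iguez-L\'opez, D.~Rule and W.~Staubach \cite{RRS} showed that the $L^2\times L^2\to L^1$ theorem of R.~Coifman and Y.~Meyer \cite{CM} survives the insertion of phases. It is natural to ask the same about the theorem of M.~Lacey and C.~Thiele \cite{LT1,LT2}, which is the case $\gamma_j=x+a_jt$ with constant $a_j$. F.~Bernicot \cite{B} allowed the symbol to depend on $x$, but kept its singular line fixed. For the end-point theory with constant coefficients, see \cite{DP}.

The question is already of interest for the translation-invariant operators
\[
H_P(f,g)(x)=\pv\int f(x-t)\,g(x-P(t))\,\frac{\dd t}{t}.
\]
Polynomials $P$ without a linear term were treated by X.~Li \cite{Li}, V.~Lie \cite{Lie1,Lie2}, and X.~Li and L.~Xiao \cite{LX}. A linear term brings the modulation invariance back at small scales. A.~Gaitan and V.~Lie \cite{GL} handled such hybrid curves, for example $at+bt^\alpha$ with $\alpha\neq1,2$, under the assumption that there is no quadratic resonance. To our knowledge the excluded case, whose model is $P(t)=at+bt^2$, has remained open, as has the problem for variable coefficients.

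Our hypotheses involve two notions from the geometry of webs \cite{BB}.

\begin{defn}
The pair $(\gamma_1,\gamma_2)$ is \emph{transversal} if the gradients of the four functions $\gamma_1$, $\gamma_2$, $x$ and $t$ are pairwise linearly independent at each point of $\supp\chi$.
\end{defn}

For $\gamma_j=x+a_jt$ this is the usual condition that $a_1$, $a_2$ and $0$ be distinct.

\begin{defn}
Given a transversal pair, use $(u,v)=(\gamma_1,\gamma_2)$ as local coordinates and write $x=\Phi(u,v)$. The \emph{curvature} of the pair is
\[
\kappa=\partial_u\partial_v\log|\Phi_u/\Phi_v|.
\]
\end{defn}

We now fix some notation in order to recall the form of the Lacey--Thiele theorem that we need. For an interval $I$ let $\av{g}_{s,I}=(|I|^{-1}\int_I|g|^s)^{1/s}$, and let $M_sg(x)=\sup_{I\ni x}\av{g}_{s,I}$ and $M=M_1$. Fix an even $\phi\in\mathcal C_c^\infty(-1,1)$ equal to one on $[-\frac12,\frac12]$, and put $K_\ell(t)=\pv\phi(t/\ell)/t$. The following is a consequence of the sparse domination theorem of A.~Culiuc, F.~Di Plinio and Y.~Ou \cite{CDO}.

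\begin{thm}\label{sparse}
Let $1<s_1,s_2,s_3<2$ and $\sum_j 1/s_j<2$. If $K=K_\ell$ or $K=K_\ell-K_{\ell'}$, then
\[
\Big|\iint F_1(u)F_2(v)F_3((1-\vartheta)u+\vartheta v)K(u-v)\dd u\dd v\Big|\leq C\int\prod_{j=1}^3M_{s_j}F_j .
\]
The constant is independent of $\ell$ and $\ell'$, and is uniform for $\vartheta$ in compact subsets of $\R\setminus\{0,1\}$.
\end{thm}

Our main result is the following.

\begin{thm}\label{main}
Let $(\gamma_1,\gamma_2)$ be transversal, let $Z=\supp\chi\cap\{t=0\}$ and let $1/p+1/q=1/r$. Then $T$ is bounded from $L^p(\R)\times L^q(\R)$ to $L^r(\R)$ in each of the following cases.
\begin{enumerate}[label={\upshape(\roman*)}]
\item\label{curved} The curvature does not vanish to infinite order at any point of $Z$, and $1<p,q,r<\infty$.
\item\label{flat} The curvature vanishes identically near $Z$, and $2<p,q<\infty$, $1<r<2$.
\end{enumerate}
Consequently $T$ is bounded in the range of \ref{flat} for every real-analytic transversal pair.
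\end{thm}

The last assertion follows from the first two by a partition of unity. It is false for general smooth pairs, as we show in Proposition \ref{counter}.

\begin{cor}\label{poly}
For every real polynomial $P$, the operator $H_P$ is bounded from $L^p(\R)\times L^q(\R)$ to $L^r(\R)$ whenever $1<p,q,r<\infty$ and $1/p+1/q=1/r$.
\end{cor}

We do not treat $r\leq1$, and we do not claim that the bound in the corollary is uniform in the coefficients of $P$.

The plan of the proof is taken from \cite{RRS}. One makes the Coifman--Meyer decomposition, moves a Littlewood--Paley projection across the Fourier integral operators at the cost of summable errors, and finishes with quadratic estimates. Here the Fourier integral operators are changes of variables, and we choose them afresh for each frequency and each interval. This removes the quadratic resonance. Where a change of variables makes the web flat to within one wavelength, we use Theorem \ref{sparse} a bounded number of times. Elsewhere we gain a power of the number of wavelengths by which flatness fails. That gain is a scale-invariant form of the trilinear smoothing inequality of M.~Christ \cite{C}, and we follow his method of local Fourier expansions and sublevel sets. The role of the curvature in such inequalities goes back to J.-L.~Joly, G.~M\'etivier and J.~Rauch \cite{JMR}. Part \ref{flat} adapts the argument of Y.~Do and C.~Thiele \cite{DT}.

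We write $A\lesssim B$ for $A\leq CB$, and $A\approx B$ when also $B\lesssim A$. Constants may depend on $\gamma_1,\gamma_2,\chi$ and the exponents, but never on frequencies or intervals. The Fourier transform is $\widehat f(\xi)=\int f(x)e^{-ix\xi}\dd x$, and $cI$ is the interval concentric with $I$ of length $c|I|$.

\section{The Proof of Theorem \ref{main}\,\ref{curved}}\label{sec2}

We begin with a normalisation that serves for both parts of the theorem. Put $(p_1,p_2,p_3)=(p,q,r')$. We must bound $\int T(f_1,f_2)f_3$ by $\prod_j\|f_j\|_{L^{p_j}}$ for smooth $f_j$. Where $|t|$ is bounded below, H\"older's inequality in $x$ suffices. So we may assume that $\chi$ is supported in an arbitrarily small neighbourhood of a point of $Z$, which we take to be the origin. After composing $f_1$ and $f_2$ with the local diffeomorphisms $\gamma_1(\cdot,0)$ and $\gamma_2(\cdot,0)$, we may also assume that $\gamma_j(x,0)=x$. This only multiplies $\kappa$ by a non-vanishing factor.

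In the coordinates $(u,v)$ we now have $\Phi(u,u)=u$, and $t$ is a non-vanishing smooth multiple of $u-v$. By transversality,
\[
\nabla\Phi(0,0)=(1-\theta,\theta)\qquad\text{for some }\theta\neq0,1.
\]
The kernel of our form is $\pv\widetilde\chi(u,v)/(u-v)$ with $\widetilde\chi$ smooth. Replacing $\widetilde\chi(u,v)$ by $\widetilde\chi(u,u)\phi((u-v)/\tau_0)$ changes it by a bounded kernel, to which H\"older's inequality applies for fixed $u-v$. It therefore remains to estimate
\begin{equation}\label{form}
\Lambda(f_1,f_2,f_3)=\iint\chi_0(u)f_1(u)f_2(v)f_3(\Phi(u,v))K_{\tau_0}(u-v)\dd u\dd v .
\end{equation}
Here $\chi_0\in\mathcal C_c^\infty(-\tau_0,\tau_0)$, and $\tau_0$ is a power of two which we may take as small as we please. We only use $\Phi$ at distance $O(\tau_0)$ from the origin, so $\nabla\Phi$ is as close as we wish to $(1-\theta,\theta)$. We may assume that each $f_j$ is supported in $[-1,1]$.

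The form \eqref{form} is the pairing of $f_1$ with the bilinear pseudodifferential operator, applied to $(f_2,f_3)$, whose symbol is
\[
\sigma(u,\eta,\zeta)=\chi_0(u)\int e^{i\varphi}K_{\tau_0}(t)\dd t,\qquad \varphi=-t\eta+(\Phi(u,u-t)-u)\zeta .
\]
Fix $c_0>0$, small in terms of $\theta$, and let $\Xi=|\eta|+|\zeta|$. We claim that
\begin{equation}\label{symbol}
|\partial_u^k\partial_{\eta,\zeta}^\alpha\sigma|\lesssim(1+\Xi)^{-|\alpha|}\qquad\text{if }|\eta+\theta\zeta|\geq c_0|\zeta|\text{ or }\Xi\lesssim1 .
\end{equation}
Since $\Phi(u,u-t)-u$ is a smooth multiple of $t$, the function $\partial_u^k\partial^\alpha_{\eta,\zeta}e^{i\varphi}$ is a sum of terms $t^{|\alpha|}(t\zeta)^{l}e^{i\varphi}$, with $l\leq k$, times smooth functions of $(u,t)$. By the oddness of the kernel, the region $|t|\lesssim(1+\Xi)^{-1}$ contributes $O((1+\Xi)^{-|\alpha|})$. When $|\eta+\theta\zeta|\geq c_0|\zeta|$ we have $|\partial_t\varphi|=|\eta+\Phi_v\zeta|\approx\Xi$. Integration by parts then shows that a dyadic region $|t|\approx\tau\geq\Xi^{-1}$ contributes $O(\tau^{|\alpha|}(\tau\Xi)^{-N})$ for every $N$. Summing gives \eqref{symbol}.

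Let $\lambda$ range over the numbers $\pm\lambda_0(1+c_0)^k$, $k\geq0$, where $\lambda_0$ is large. Choose $\psi_3\in\mathcal C_c^\infty$, supported in $[1-c_0,1+c_0]$, such that $\sum_\lambda\psi_3(\zeta/\lambda)=1$ for $|\zeta|\geq\lambda_0$. Choose $\psi_2\in\mathcal C_c^\infty$ equal to one within distance $(|\theta|+2)c_0$ of $-\theta$, and supported within twice that distance. Then
\[
m(\eta,\zeta)=\sum_\lambda\psi_2(\eta/\lambda)\psi_3(\zeta/\lambda)
\]
belongs to $S^0_{1,0}(1,2)$, and equals one when $|\eta+\theta\zeta|\leq c_0|\zeta|$ and $|\zeta|\geq\lambda_0$. By \eqref{symbol}, $(1-m)\sigma\in S^0_{1,0}(1,2)$. The Coifman--Meyer theorem \cite{CM,GT} says that such a symbol gives a bounded operator from $L^{p_2}\times L^{p_3}$ to $L^{p_1'}$. Writing $P^j_\lambda=\psi_j(D/\lambda)$, we are left with
\[
\sum_\lambda\Lambda(f_1,P^2_\lambda f_2,P^3_\lambda f_3).
\]

Next we move the frequency localisation across the change of variables and onto $f_1$. Let $\psi_1\in\mathcal C_c^\infty(\R\setminus\{0\})$ equal one within distance $|1-\theta|/2$ of $\theta-1$. Suppose that $\psi_1(\xi/\lambda)\neq1$, $\eta/\lambda\in\supp\psi_2$ and $\zeta/\lambda\in\supp\psi_3$. Then the $u$-derivative of $u\xi+(u-t)\eta+\Phi(u,u-t)\zeta$ is
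\[
\xi+\eta+(\Phi_u+\Phi_v)\zeta=\xi+\lambda(1-\theta+O(c_0)),
\]
which has size $|\xi|+|\lambda|$. Hence the integral of the corresponding exponential against $\chi_0(u)\dd u$ is $O((|\xi|+|\lambda|)^{-N})$, and so is its $t$-derivative. As $\|\widehat f_j\|_{L^\infty}\lesssim\|f_j\|_{L^{p_j}}$, we obtain
\begin{equation}\label{commute}
|\Lambda(f_1-P^1_\lambda f_1,P^2_\lambda f_2,P^3_\lambda f_3)|\lesssim|\lambda|^{-1}\prod_j\|f_j\|_{L^{p_j}},
\end{equation}
which is summable in $\lambda$.

The difficulty now lies in a single frequency $\lambda$. One may linearise $\Phi$ only at scales below $|\lambda|^{-1/2}$, while the curvature gives decay, at best, at scales above $|\lambda|^{-1/3}$. There are about $\log|\lambda|$ dyadic scales in between. However, on each interval three changes of variables will remove the part of $\Phi$ that is not due to curvature. They alter the frequency only by a bounded factor and they preserve maximal functions. We therefore state the estimate for one frequency in terms of maximal functions.

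\begin{thm}\label{single}
Suppose that $\kappa$ does not vanish to infinite order at the origin and that $\tau_0$ is small. Let $s_1,s_2,s_3$ be as in Theorem \ref{sparse}, and let $\M_j=M_{s_j}\circ M_{s_j}\circ M_{s_j}$. Let $\omega\in\mathcal C_c^\infty(-1,1)$ have integral zero, and put $\omega_\lambda(x)=\lambda\omega(\lambda x)$. Then, uniformly for all large $\lambda$ and all Schwartz functions $g_j$,
\[
|\Lambda(g_1,g_2,\omega_\lambda*g_3)|\lesssim\int\prod_{j=1}^3\M_jg_j .
\]
\end{thm}

This is proved in Section \ref{sec3}. To apply it, note that at most one $p_j$ is less than two, so $\sum_j1/\min(p_j,2)<2$. We can thus choose admissible $s_j<\min(p_j,2)$. Choose $\omega$ so that $\widehat\omega$ does not vanish on $\pm\supp\psi_3$. Then $P^3_\lambda f_3=\omega_{|\lambda|}*g_{3,\lambda}$, where $g_{3,\lambda}$ is again a Littlewood--Paley piece of $f_3$. With $g_{j,\lambda}=P^j_\lambda f_j$ for $j=1,2$, we find that
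\begin{align*}
\sum_\lambda|\Lambda(P^1_\lambda f_1,P^2_\lambda f_2,P^3_\lambda f_3)|
&\lesssim\int\prod_{j}\Big(\sum_\lambda|\M_jg_{j,\lambda}|^2\Big)^{1/2}\\
&\lesssim\prod_j\Big\|\Big(\sum_\lambda|g_{j,\lambda}|^2\Big)^{1/2}\Big\|_{L^{p_j}}\lesssim\prod_j\|f_j\|_{L^{p_j}},
\end{align*}
by the inequalities of H\"older, Fefferman--Stein \cite{FS} and Littlewood--Paley. Together with \eqref{commute}, this proves Theorem \ref{main}\,\ref{curved}.

\section{Proof of Theorem \ref{single}}\label{sec3}

We absorb $\chi_0$ into $g_1$ and write $h=\omega_\lambda*g_3$. Then
\begin{equation}\label{peetre}
|h(x')|+\lambda^{-1}|h'(x')|\lesssim Mg_3(x)\qquad\text{whenever }|x-x'|\lesssim\lambda^{-1}.
\end{equation}
Throughout this section $I^*$ denotes a dilate of $I$ by a factor which depends only on $\theta$, and which may increase finitely many times. We fix a constant $L=L(\theta)$ that is at least twice as large as all these factors. Errors will be handled by the following lemma.

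\begin{lem}\label{positive}
Let $\Psi$ be a $\mathcal C^1$ function with $\Psi(u,u)=u$ whose gradient is close to $(1-\theta,\theta)$. If $1\leq r_j\leq\infty$ and $\sum_j1/r_j\leq2$, then
\begin{equation}\label{young}
\iint_{u\in I,\ |u-v|\leq|I|}|g_1(u)g_2(v)g_3(\Psi(u,v))|\dd u\dd v\lesssim|I|^2\prod_j\av{g_j}_{r_j,I^*}.
\end{equation}
Consequently, for $0<\delta\leq|I|$,
\begin{equation}\label{strip}
\frac1\delta\iint_{u\in I,\ |u-v|\leq\delta}|g_1(u)g_2(v)g_3(\Psi(u,v))|\dd u\dd v\lesssim\int_I\prod_jM_{s_j}g_j .
\end{equation}
\end{lem}

\begin{proof}
Any two of $u$, $v$ and $\Psi$ form a coordinate system. This gives \eqref{young} when $(r_1,r_2,r_3)$ is a permutation of $(1,1,\infty)$, and the other cases follow by interpolation and H\"older's inequality. For \eqref{strip}, cut $I$ into intervals $I'$ of length between $\delta$ and $2\delta$, and use $\av{g}_{s,(I')^*}\lesssim\inf_{I'}M_sg$.
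\end{proof}

For an interval $I\subset[-\tau_0,\tau_0]$ we set
\[
Q_I=LI\times LI,\qquad \kappa_I=\sup_{Q_I}|\kappa|,\qquad \epsilon_I=|I|^2\kappa_I .
\]
By hypothesis there is a $d$ such that $\sum_{|\alpha|\leq d}|\partial^\alpha\kappa|\gtrsim1$ near the origin. Take any point of $Q_I$. The Taylor polynomial of $\kappa$ of degree $d$ at this point has supremum on $Q_I$ comparable to $\sum_{|\alpha|\leq d}|I|^{|\alpha|}|\partial^\alpha\kappa|\gtrsim|I|^d$, while the remainder is $O(|I|^{d+1})$. So for small $\tau_0$ we have, everywhere on $Q_I$ and for each multi-index $\beta$,
\begin{equation}\label{type}
\sum_{|\alpha|\leq d}|I|^{|\alpha|}|\partial^\alpha\kappa|\approx\kappa_I\gtrsim|I|^d,
\qquad |I|^{|\beta|}|\partial^\beta\kappa|\lesssim\kappa_I .
\end{equation}

The next lemma is a quantitative form of the classical fact that a web with zero curvature can be straightened \cite{BB}.

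\begin{lem}\label{normal}
Let $I\subset[-\tau_0,\tau_0]$ have centre $c$. There are smooth functions $a$ and $b$, defined near the origin and with derivatives bounded independently of $I$, such that $(a',b')$ is close to $(1-\theta,\theta)$ and the following holds. If $w=a+b$ and
\[
R(u,v)=w(\Phi(u,v))-a(u)-b(v),
\]
then $R(u,u)=0$ and $|\partial^\alpha R|\lesssim\epsilon_I|I|^{1-|\alpha|}$ on $5I\times5I$ for $|\alpha|\leq2$. Moreover,
\begin{equation}\label{HI}
H_I(u,v):=\log\frac{\Phi_u(u,v)/a'(u)}{\Phi_v(u,v)/b'(v)}=\int_c^u\!\int_c^v\kappa .
\end{equation}
The lemma also holds if $\kappa$ vanishes identically, and then $R=0$.
\end{lem}

\begin{proof}
Define $a$ and $b$ by $a(0)=b(0)=0$ and
\[
a'(u)=\frac{\Phi_u(u,c)\Phi_v(c,c)}{\Phi_v(u,c)},\qquad b'(v)=\frac{\Phi_v(c,v)\Phi_u(c,c)}{\Phi_u(c,v)} .
\]
Then $H_I$ vanishes when $u=c$ and when $v=c$, and its mixed derivative is $\kappa$. This gives \eqref{HI}. By \eqref{type}, $|\partial^\alpha H_I|\lesssim\epsilon_I|I|^{-|\alpha|}$ on $Q_I$. In the coordinates $y=a(u)$, $z=b(v)$, the function
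\[
G:=R_y-R_z=w'(\Phi)\frac{\Phi_v}{b'}\big(e^{H_I}-1\big)
\]
obeys the same bounds. Since $\Phi(u,u)=u$, we have $R=0$ on the curve $u=v$. As $w'$ is close to one, each line on which $y+z$ is constant meets this curve transversally, at the point where $u=v=w^{-1}(y+z)$. Therefore
\[
R(y,z)=\int_{a(w^{-1}(y+z))}^{y}G(y',y+z-y')\dd y'.
\]
For $(u,v)\in5I\times5I$, the segment of integration has length $O(|I|)$ and lies in the image of $I^*\times I^*$. Differentiating this formula gives the bounds on $R$.
\end{proof}

The number of wavelengths by which the web fails to be straight over $I$ is
\[
\mu_I=\lambda|I|\epsilon_I=\lambda|I|^3\kappa_I .
\]
We consider the dyadic intervals $I\subset[-\tau_0,\tau_0)$, and call $I$ \emph{flat} if $\mu_I\leq1$ and \emph{curved} otherwise. If $I'$ is a child of $I$, then $\mu_{I'}\leq\mu_I/8$. Hence subintervals of flat intervals are flat, and the maximal flat intervals form a finite partition $\mathcal J$ of $[-\tau_0,\tau_0)$. Put
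\[
\Lambda[I,K]=\int_Ig_1(u)\int g_2(v)h(\Phi(u,v))K(u-v)\dd v\dd u .
\]
Telescoping the kernel, we obtain
\begin{equation}\label{split}
\Lambda(g_1,g_2,h)=\sum_{I\text{ curved}}\Lambda[I,K_{|I|}-K_{|I|/2}]+\sum_{J\in\mathcal J}\Lambda[J,K_{|J|}].
\end{equation}
We estimate the two kinds of terms in Propositions \ref{smoothing} and \ref{flatprop}. For the first we need the sublevel set theorem of A.~Carbery, M.~Christ and J.~Wright \cite{CCW}: for each $\alpha\neq0$ there are $C,c>0$ such that every smooth real $D$ with $|\partial^\alpha D|\geq1$ on $[0,1]^2$ satisfies $|\{|D|\leq\rho\}|\leq C\rho^c$ for all $\rho>0$.

\begin{lem}\label{sublevel}
There is $c_1>0$ such that, for all measurable real functions $U,V$ and all $\rho>0$,
\[
\big|\{(u,v)\in5I\times5I:|H_I(u,v)-U(u)-V(v)|\leq\rho\epsilon_I\}\big|\lesssim\rho^{c_1}|I|^2 .
\]
\end{lem}

\begin{proof}
We may assume $\rho\leq1$. Rescale $5I\times5I$ to the unit square and call the rescaled set $E$. By two applications of the Cauchy--Schwarz inequality, $|E|^4$ is at most the measure of the set of $(u,v,u',v')$ for which the four points $(u,v)$, $(u',v)$, $(u,v')$, $(u',v')$ lie in $E$. For these,
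\[
D=\epsilon_I^{-1}\big(H_I(u',v')-H_I(u,v')-H_I(u',v)+H_I(u,v)\big)
\]
satisfies $|D|\leq4\rho$. Fix $(u,v)$. In the rescaled variables $\partial_{u'}\partial_{v'}D=25\kappa/\kappa_I$. By \eqref{type}, we can cut the unit square into $O(1)$ squares, on each of which some derivative of this function of order at most $d$ is bounded below in modulus. The theorem just quoted applies on each of them.
\end{proof}

\begin{prop}\label{smoothing}
There is $\delta>0$ such that, for every curved $I$,
\[
|\Lambda[I,K_{|I|}-K_{|I|/2}]|\lesssim\mu_I^{-\delta}|I|\prod_j\av{g_j}_{s_j,I^*}.
\]
\end{prop}

\begin{proof}
Write $\ell=|I|$, $\epsilon=\epsilon_I$ and $\mu=\mu_I$, and denote the form by $\Lambda_I$. Since $\lambda\ell=\mu/\epsilon\geq1$, it depends only on the restrictions of the $g_j$ to $I^*$. By \eqref{young} it is $O(\ell\prod_j\av{g_j}_{r_j,I^*})$ whenever $r_j\geq1$ and $\sum_j1/r_j\leq2$. As $s_j>1$ and $\sum_j1/s_j<2$, interpolation reduces our task to proving that
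\[
|\Lambda_I|\lesssim\mu^{-\delta}\ell\qquad\text{when }|g_j|\leq1\text{ and }\mu\text{ is large}.
\]

In the coordinates $y=a(u)$, $z=b(v)$ of Lemma \ref{normal},
\[
\Lambda_I=\ell^{-1}\iint F_1(y)F_2(z)F_3(W(y,z))\mathcal K(y,z)\dd y\dd z .
\]
Here $F_1$ and $F_2$ are bounded and supported in $a(I)$ and $b(3I)$, the function $\mathcal K$ is bounded with Lipschitz constant $O(1/\ell)$, and
\[
F_3=h\circ w^{-1},\qquad W=w(\Phi)=y+z+R .
\]
On the image of $5I\times5I$ we have $W_y,W_z\in[\frac12,2]$, $|\nabla^2W|\lesssim\epsilon/\ell$ and $\log(W_y/W_z)=H_I$.

The change of variables has not altered the frequency of the third function. Indeed $|F_3|\lesssim1$ and $|F_3'|\lesssim\lambda$. Also $h$ has a primitive of size $O(1/\lambda)$, because $\int\omega=0$. Integrating $hw'$ by parts, we see that $F_3$ has one as well.

Let $\tau=\ell\mu^{-2/3}$, and take $\varrho\in\mathcal C_c^\infty(-1,1)$ with integral one. We replace $(y,z)$ by $(y+\tau\alpha,z+\tau\beta)$, average against $\varrho(\alpha)\varrho(\beta)$, freeze $\mathcal K$ and linearise $W$. The integrand changes by $O(\tau/\ell+\lambda\epsilon\tau^2/\ell)=O(\mu^{-1/3})$. Thus
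\begin{equation}\label{average}
|\Lambda_I|\lesssim\ell\mu^{-1/3}+\ell^{-1}\iint_{a(4I)\times b(4I)}|S(y,z)|\dd y\dd z,
\end{equation}
where, with $W$ and its derivatives evaluated at $(y,z)$,
\[
S(y,z)=\iint F_1(y+\tau\alpha)F_2(z+\tau\beta)F_3\big(W+\tau(W_y\alpha+W_z\beta)\big)\varrho(\alpha)\varrho(\beta)\dd\alpha\dd\beta .
\]
Let $\widetilde\varrho\in\mathcal C_c^\infty$ equal one on $[-4,4]$. Let $A_y$, $B_z$ and $C_{y,z}$ be the Fourier transforms of $F_1(y+\tau\,\cdot)\varrho$, $F_2(z+\tau\,\cdot)\varrho$ and $F_3(W+\tau\,\cdot)\widetilde\varrho$. Then
\[
S(y,z)=\frac1{2\pi}\int A_y(-W_y\xi)B_z(-W_z\xi)C_{y,z}(\xi)\dd\xi .
\]
The three transforms are bounded in $L^2$, in $L^\infty$ and in Lipschitz norm. Using the primitive of $F_3$, we also have
\begin{equation}\label{high}
|C_{y,z}(\xi)|\lesssim\frac{1+|\xi|}{\lambda\tau}=(1+|\xi|)\,\epsilon\mu^{-1/3}.
\end{equation}

Let $\nu=\mu^{-\delta}$ with $0<\delta<1/6$, and suppose that $|S(y,z)|\geq\nu$. By the Cauchy--Schwarz inequality, the set where one of the three factors is smaller than $c\nu$ contributes $O(c\nu)$ to the integral. So, for a small constant $c$, there is a $\xi$ at which all three factors have modulus at least $c\nu$. By \eqref{high}, $|\xi|\gtrsim\nu\mu^{1/3}/\epsilon$, which is large.

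The $L^2$ and Lipschitz bounds show that at most $N=O(\nu^{-3})$ integers lie within distance one of the set $\{|A_y|\geq c\nu\}$. List the non-zero ones measurably as $m_1(y),\dots,m_N(y)$, filling any unused places with $1$. Define $n_1(z),\dots,n_N(z)$ from $B_z$ in the same way. For some $i$ and $k$ we have $|W_y\xi+m_i(y)|\leq1$ and $|W_z\xi+n_k(z)|\leq1$, and therefore
\[
\big|H_I-\log|m_i(y)|+\log|n_k(z)|\big|\lesssim|\xi|^{-1}\lesssim\epsilon\nu^{-1}\mu^{-1/3}.
\]
By Lemma \ref{sublevel}, the set where $|S|\geq\nu$ has measure $O(\nu^{-6}(\nu^{-1}\mu^{-1/3})^{c_1}\ell^2)$. For small $\delta$ this is $O(\nu\ell^2)$. Since $S$ is bounded, \eqref{average} gives $|\Lambda_I|\lesssim\nu\ell$.
\end{proof}

\begin{prop}\label{flatprop}
For every flat $J$ we have $|\Lambda[J,K_{|J|}]|\lesssim\int_{J^*}\prod_j\M_jg_j$.
\end{prop}

\begin{proof}
Let $\ell_k=|J|^{2^k}$, and let $k_0\geq0$ be the first index with $\ell_{k_0}\leq\lambda^{-1/2}$. By \eqref{type} and flatness, $|J|\lesssim\lambda^{-1/(d+3)}$. For large $\lambda$, therefore, $k_0$ is bounded in terms of $d$. Write
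\[
K_{|J|}=K_{\ell_{k_0}}+\sum_{k<k_0}\big(K_{\ell_k}-K_{\ell_k^2}\big).
\]
Let $K$ be one of these boundedly many kernels and let $\ell$ be the corresponding $\ell_k$. It suffices to prove that
\begin{equation}\label{block}
|\Lambda[I,K]|\lesssim\int_{I^*}\prod_j\M_jg_j
\end{equation}
for each dyadic $I\subset J$ of length $\ell$. Such an $I$ is flat. Let $c$ be its centre.

If $K=K_{\ell_{k_0}}$, put $\Psi(u,v)=(1-\vartheta)u+\vartheta v$ with $\vartheta=\Phi_v(c,c)$. Then $|\Phi-\Psi|\lesssim\ell|u-v|$ on $I\times3I$. Otherwise put $\Psi(u,v)=w^{-1}(a(u)+b(v))$, with the functions given by Lemma \ref{normal} for $I$. Then $|\Phi-\Psi|\lesssim|R|\lesssim\epsilon_I|u-v|$. In both cases
\[
|\Phi-\Psi|\lesssim\frac{|u-v|}{\lambda\ell},\qquad\text{and so}\qquad|h(\Phi)-h(\Psi)|\lesssim\frac{|u-v|}{\ell}Mg_3(\Psi)
\]
by \eqref{peetre}. By \eqref{strip}, we may replace $\Phi$ by $\Psi$ in \eqref{block}. We may also restrict $g_1$, $g_2$ and $h$ to $I$, $3I$ and $I^*$.

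In the first case, \eqref{block} now follows from Theorem \ref{sparse}. Indeed, outside $2I^*$ the product of the three maximal functions is at most a constant times
\begin{equation}\label{tail}
\av{g_1}_{s_1,I^*}\av{g_2}_{s_2,I^*}\av{h}_{s_3,I^*}\big(\ell/|x-c|\big)^{\sum_j1/s_j}.
\end{equation}
As $\sum_j1/s_j>1$, the integral of \eqref{tail} over that set is controlled by the right-hand side of \eqref{block}.

In the second case we use the coordinates $y=a(u)$, $z=b(v)$. The form becomes
\[
\iint F_1(y)F_2(z)F_3(y+z)K(u-v)\dd y\dd z,
\]
where $F_1,F_2,F_3$ are the restricted functions composed with $a^{-1},b^{-1},w^{-1}$, with the Jacobians absorbed. The web is now straight, but the singular curve $u=v$ is not. Let $\mathcal A(y,z)$ be the first-order Taylor polynomial of $a^{-1}(y)-b^{-1}(z)$ at $(a(c),b(c))$. Then $|u-v-\mathcal A|\lesssim\ell^2$ on $I^*\times I^*$. Since $K=K_\ell-K_{\ell^2}$ satisfies $|K'(t)|\lesssim(\ell^2+|t|)^{-2}$, we have
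\[
|K(u-v)-K(\mathcal A+\varsigma)|\lesssim\frac{\ell^2}{(\ell^2+|u-v|)^2}\qquad\text{for all }|\varsigma|\leq\ell^2 .
\]
Apply \eqref{strip} with $\delta=2^i\ell^2$ and sum the resulting geometric series in $i\geq0$. This allows us to replace $K(u-v)$ by $K(\mathcal A+\varsigma)$, uniformly in $\varsigma$.

After affine changes of variables, the new form is that of Theorem \ref{sparse}, with $\vartheta=b'(c)/w'(c)$ close to $\theta$. It is therefore bounded by a constant times the integral of
\[
M_{s_1}F_1(y)\,M_{s_2}F_2(z)\,M_{s_3}F_3(y+z)
\]
along the line $\mathcal A+\varsigma=0$. The part of the line outside the image of $I^*\times I^*$ is treated as in \eqref{tail}. On the rest we have $|u-v|\leq C\ell^2$. Maximal functions are preserved, up to constants, by bi-Lipschitz changes of variables. Averaging over $|\varsigma|\leq\ell^2$, we arrive at
\[
\frac1{\ell^2}\iint_{u\in I^*,\ |u-v|\leq C\ell^2}M_{s_1}g_1(u)\,M_{s_2}g_2(v)\,M_{s_3}(Mg_3)(\Psi(u,v))\dd u\dd v .
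\]
One more application of \eqref{strip} gives \eqref{block}.
\end{proof}

We can now sum \eqref{split}. By Proposition \ref{smoothing}, the first sum is at most a constant times
\[
\int\Big(\sum_{I\ni x,\ \mu_I>1}\mu_I^{-\delta}\Big)\prod_jM_{s_j}g_j(x)\dd x .
\]
The inner sum is bounded, since $\mu_I$ grows at least eightfold from child to parent.

For the second sum, Proposition \ref{flatprop} shows that it is enough for the intervals $J^*$, $J\in\mathcal J$, to have bounded overlap. Suppose that $J^*$ meets $(J')^*$ and that $|J'|/|J|$ is sufficiently small. By the choice of $L$, the parent $I$ of $J'$ satisfies $Q_I\subset Q_J$. Hence $\mu_I\leq\mu_J\leq1$, contrary to the maximality of $J'$. So members of $\mathcal J$ whose dilates meet have comparable lengths. As they are disjoint, the overlap is bounded. This completes the proof of Theorem \ref{single}.

\section{The Proof of Theorem \ref{main}\,\ref{flat}}

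When $\kappa$ vanishes, the number of kernels in the proof of Proposition \ref{flatprop} is no longer bounded. We use the wave packet transform instead. On $X=\R\times\R\times(0,\infty)$ let
\[
\mathcal WF(x,\eta,t)=\int F(y)e^{i\eta(x-y)}t^{-1}\psi\Big(\frac{x-y}t\Big)\dd y .
\]
Given $\beta$, a \emph{$\beta$-tent} of \emph{height} $s$ and \emph{frequency} $\xi$ is a set
\[
\mathcal T=\{(x,\eta,t)\in X:\ |x-x_0|\leq s-t,\ |\eta-\xi-\beta/t|\leq1/t\}.
\]
Given $b_0>0$, the \emph{size} of a function $G$ on $\mathcal T$ is
\[
\sup_{\mathcal T}|G|+\Big(\frac1s\int_{\mathcal T\cap\{|\eta-\xi|>b_0/t\}}|G|^2\dd x\dd\eta\dd t\Big)^{1/2}.
\]
Let $N_\beta(G,\alpha)$ be the infimum of the total height of a countable family of $\beta$-tents whose union $E$ is such that $G\mathbf 1_{X\setminus E}$ has size at most $\alpha$ on every $\beta$-tent. The following is Theorem 5.1 of \cite{DT}.

\begin{thm}\label{embedding}
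Let $|\beta|\leq0.9$ and $0<b_0\leq2^{-8}$. Let $\psi$ be a Schwartz function such that $\widehat\psi$ is supported in a sufficiently small neighbourhood of the origin, depending on $b_0$. Then, for $2<p<\infty$,
\[
\int_0^\infty\alpha^{p-1}N_\beta(\mathcal WF,\alpha)\dd\alpha\lesssim\|F\|_{L^p}^p .
\]
\end{thm}

We return to \eqref{form}, where now $2<p_1,p_2,p_3<\infty$. Lemma \ref{normal} with $I=[-\tau_0,\tau_0]$ gives $w(\Phi)=a(u)+b(v)$. Let $y=a(u)$, $z=b(v)$ and $\Gamma=b\circ a^{-1}$, so that $u-v$ is a non-vanishing smooth multiple of $\Gamma(y)-z$. Discarding a bounded kernel as in Section \ref{sec2}, we are left with
\[
\Lambda'(F_1,F_2,F_3)=\pv\iint F_1(y)F_2(z)F_3(y+z)\frac{\dd y\dd z}{\Gamma(y)-z}
\]
for smooth $F_j$ supported near the origin. We extend $\Gamma$ to $\R$ with $\Gamma''$ bounded and with $\Gamma'$ as close as we wish to $m_0=\theta/(1-\theta)$. Note that $m_0\neq0,-1$. Thus $y\mapsto\Gamma(y)$ and $y\mapsto y+\Gamma(y)$ are bi-Lipschitz. By H\"older's inequality, any kernel dominated by an integrable function of $\Gamma(y)-z$ gives a bounded form.

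Choose $\beta>0$ so that the three distinct numbers $\beta_1=-m_0\beta$, $\beta_2=\beta$ and $\beta_3=0$ lie in $[-0.9,0.9]$. Choose $b_0\leq2^{-8}$ less than half the least distance between them. Take $\psi$ as in Theorem \ref{embedding}, with $\widehat\psi\geq0$, $\widehat\psi(0)>0$ and $\supp\widehat\psi\subset(-\beta/4,\beta/4)$. Let $G_j=\mathcal WF_j\circ\pi_j$, where $\pi_1,\pi_2,\pi_3$ send $(x,\eta,t)$ to
\[
(x,\eta+\beta_1/t,t),\qquad(\Gamma(x),\eta+\beta_2/t,t),\qquad(x+\Gamma(x),-\eta,t)
\]
respectively.

\begin{lem}\label{outer}
We have $\int_X|G_1G_2G_3|\lesssim\prod_j\|F_j\|_{L^{p_j}}$.
\end{lem}

\begin{proof}
Assume that the norms equal one. For $n\in\mathbb Z$, Theorem \ref{embedding} provides unions $E_{j,n}$ of $\beta_j$-tents, off which $\mathcal WF_j$ has size at most $2^{n/p_j}$, and whose total heights $N_{j,n}$ satisfy $\sum_n2^nN_{j,n}\lesssim1$. The map $\pi_j$ has Jacobian of size one. It sends each $0$-tent into a $\beta_j$-tent of comparable height and the same frequency (the opposite frequency if $j=3$), and its inverse has the corresponding property. So $E_n=\bigcup_j\pi_j^{-1}(E_{j,n})$ is covered by $0$-tents of total height $O(N_n)$, where $N_n=\sum_jN_{j,n}$.

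Let $\mathcal T$ be one of these, with height $s$ and frequency $\xi$. The three regions $|\eta-\xi+\beta_j/t|\leq b_0/t$ are disjoint. Hence $\mathcal T$ splits into three sets, each of which avoids two of the regions. On each set we estimate two factors in $L^2$ and the third in $L^\infty$. This gives
\[
\int_{\mathcal T\setminus E_{n+1}}|G_1G_2G_3|\lesssim2^ns,\qquad\text{and so}\qquad\int_{E_n\setminus E_{n+1}}|G_1G_2G_3|\lesssim2^nN_n .
\]
A point at which $G_1G_2G_3\neq0$ lies in $E_n$ for all very negative $n$. It does not lie in $E_n$ for large $n$, since $N_n\to0$. Summing over $n$ finishes the proof.
\end{proof}

It remains to relate this integral to $\Lambda'$. Let
\[
\Theta(\rho,\rho')=\psi(\rho)\psi(\rho')\psi(\rho+\rho')e^{i\beta(\rho'-m_0\rho)},
\]
which is a Schwartz function on $\R^2$. Integrating first in $\eta$ and then substituting $x=y+t\rho$, we find that
\[
\iint G_1G_2G_3\dd\eta\dd x=\frac{2\pi}{t^2}\iint F_1(y)F_2(z)F_3(y+z)\int\Theta\Big(\rho,\frac{\Gamma(y+t\rho)-z}t\Big)\dd\rho\dd y\dd z .
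\]
Put $s=(\Gamma(y)-z)/t$ and $m=\Gamma'(y)$. The second argument of $\Theta$ is both $s+m\rho+O(t\rho^2)$ and $s+O(|\rho|)$. So the inner integral equals
\[
k_m(s)+O\big(t(1+|s|)^{-2}\big),\qquad\text{where }k_m(s)=\int\Theta(\rho,s+m\rho)\dd\rho .
\]
After integration over $0<t<1$, the error gives a kernel dominated by an integrable function of $\Gamma(y)-z$.

For the main term, we compute
\[
\widehat{k_m}(\xi)=\widehat\Theta(-m\xi,\xi)=\frac1{2\pi}\int\widehat\psi(m_0\beta-m\xi-\xi')\,\widehat\psi(\xi-\beta-\xi')\,\widehat\psi(\xi')\dd\xi'.
\]
This is non-negative, is supported in $[\beta/2,3\beta/2]$, and is positive at $\xi=\beta$ when $m$ is close to $m_0$. Hence $c(m)=\int_0^\infty\widehat{k_m}(\xi)\dd\xi/\xi$ is smooth and bounded below for such $m$. The distribution $\int_0^\infty t^{-2}k_m(\cdot/t)\dd t$ has Fourier transform $c(m)\mathbf 1_{(0,\infty)}$, so it equals
\[
c(m)\Big(\frac12\delta_0+\frac i{2\pi}\pv\frac1{(\cdot)}\Big).
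\]
The range $t>1$ contributes a bounded kernel, and the Dirac mass is handled by H\"older's inequality. We conclude that
\[
\int_0^1\!\!\iint G_1G_2G_3\dd\eta\dd x\dd t=i\Lambda'\big(c(\Gamma')F_1,F_2,F_3\big)+O\Big(\prod_j\|F_j\|_{L^{p_j}}\Big).
\]
Replacing $F_1$ by $F_1/c(\Gamma')$ and using Lemma \ref{outer}, we obtain Theorem \ref{main}\,\ref{flat}.

\section{Proof of Corollary \ref{poly} and a counterexample}

For large $t$ we rely on the theorem of Lie \cite{Lie1,Lie2} on non-flat curves, whose hypotheses concern only the behaviour of the curve near $0$ and near $\infty$. We use the following special case.

\begin{thm}\label{lie}
Let $\gamma\in\mathcal C^\infty(\R)$ agree near the origin with a non-zero polynomial having no constant or linear term, and agree outside a compact set with a polynomial of degree at least two. Then $H_\gamma$ is bounded from $L^p\times L^q$ to $L^r$ for $1<p,q,r<\infty$ with $1/p+1/q=1/r$.
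\end{thm}

\begin{proof}[Proof of Corollary \ref{poly}]
By translating $g$ we may assume that $P(0)=0$. If $P$ is linear, the result is that of \cite{LT2}, or follows from the boundedness of the Hilbert transform. So let $\deg P\geq2$. If $P'(0)=0$, Theorem \ref{lie} applies. If $P'(0)=1$, the same theorem applies to $t+P(-t)$, and the corresponding operator is, up to sign, an adjoint of $H_P$.

Suppose then that $P'(0)\neq0,1$. The pair $(x-t,x-P(t))$ is transversal for small $t$. If its curvature vanished identically, Lemma \ref{normal} would give $a(x-t)+b(x-P(t))=w(x)$ near the origin. Differentiating in $t$ and in $x$ yields
\[
\frac{a'(x-t)}{w'(x)}=\frac{P'(t)}{P'(t)-1}.
\]
Applying $\partial_x\partial_t\log|\cdot|$, we see that $\log|a'|$ is affine. The rational function on the right would then be an exponential, hence a constant, contradicting $\deg P\geq2$. Being analytic, the curvature therefore vanishes to at most finite order. Theorem \ref{main}\,\ref{curved} bounds the part of $H_P$ with kernel $K_{\tau}$, for small $\tau$, locally in $x$. The global bound follows by translation invariance and H\"older's inequality for sums.

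For the remaining part, take a smooth $\gamma$ equal to $t^2$ near the origin and to $P$ for $|t|\geq\tau/2$. Write $\phi(t/\tau)=\int\varrho(s)e^{ist}\dd s$ with $\varrho\in L^1$. Since $e^{ist}=e^{isx}e^{-is(x-t)}$, the part of $H_\gamma$ with kernel $K_\tau$ is an integral of modulated copies of $H_\gamma$ against $\varrho$. By Theorem \ref{lie} it is bounded. Hence so is the part of $H_\gamma$ with kernel $(1-\phi(t/\tau))/t$, and this is exactly the remaining part of $H_P$.
\end{proof}

Finally we show that Theorem \ref{main} needs some hypothesis beyond smoothness. The example is of the kind familiar from Hilbert transforms along flat curves \cite{SW}.

\begin{prop}\label{counter}
There is a smooth transversal pair for which $T$ is not bounded from $L^p\times L^q$ to $L^r$ for any exponents.
\end{prop}

\begin{proof}
Let $E(t)=e^{-1/t}$ for $t>0$ and $E(t)=0$ for $t\leq0$. The pair $\gamma_1=x-t$, $\gamma_2=x+t+E(t)$ is transversal. Take $\phi\geq0$ and $\chi(x,t)=\phi(x)\phi(t)$. Let $f=g$ be the product of $e^{i\lambda x}$ with a fixed smooth cut-off equal to one on $[-3,3]$. For $|x|\leq1/2$ and $0<\delta<1/2$, the evenness of $\phi$ gives
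\[
|T(f,g)(x)|=\Big|\int_0^1\big(e^{i\lambda E(t)}-1\big)\phi(t)\frac{\dd t}t\Big|\geq\int_\delta^{1/2}\big(1-\cos\lambda E(t)\big)\frac{\dd t}t .
\]
By the Riemann--Lebesgue lemma, the right-hand side tends to $\log(1/(2\delta))$ as $\lambda\to\infty$. Since $\delta$ is arbitrary and the norms of $f$ and $g$ do not depend on $\lambda$, the operator is unbounded.
\end{proof}

\end{document}
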